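\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\S{\mathbb S}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\T{\mathbb T}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\newtheorem*{problem}{Open Problems}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{add}[theorem]{Addendum}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{exk}{Example: the K3 surface}

\begin{document}
\title{Anosov diffeomorphisms on sphere bundles and on four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bundle of even-dimensional spheres over an arbitrary closed manifold carries no Anosov diffeomorphism. This removes both the transitivity assumption and the restriction on the base from theorems of Gogolev and Rodriguez Hertz. We also prove that every transitive Anosov diffeomorphism of a closed four-manifold is topologically conjugate to an affine automorphism of a flat manifold. In particular, a closed four-manifold with a non-trivial higher homotopy group carries no transitive Anosov diffeomorphism.
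\end{abstract}
\maketitle

\section{Introduction}

Manifolds in this paper are smooth and, unless they are infinite covers, closed and connected. A diffeomorphism $f\colon M\to M$ is {\it Anosov} if $TM$ has a continuous $df$-invariant splitting $E^u\oplus E^s$ such that, for some continuous Riemannian metric and some $\theta<1$,
$$
\|df|_{E^s}\|\le\theta,\qquad \|df^{-1}|_{E^u}\|\le\theta .
$$
It is {\it transitive} if it has a dense orbit. We take $f$ to be $C^\infty$, which is no loss by structural stability.

A conjecture going back to Anosov and Smale~\cite{Sm} predicts that every Anosov diffeomorphism is topologically conjugate to an affine automorphism of an infranilmanifold. Franks and Newhouse~\cite{Fr,New} proved that if $E^u$ or $E^s$ is a line field, then $f$ is conjugate to a toral automorphism. This settles dimensions two and three.

The conjecture would force all higher homotopy groups of $M$ to vanish. Starting from Ghys' question about $\S^2\times\S^2$, Gogolev and Rodriguez Hertz~\cite{GRH} studied manifolds for which they do not vanish. They excluded transitive Anosov diffeomorphisms on $\S^{2n}$-bundles over manifolds of dimension at most $2n$, and on products of spheres with an even-dimensional factor. We have two main results. The first removes both transitivity and the condition on the base. The second proves the Anosov--Smale conjecture for transitive diffeomorphisms in dimension four.

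\begin{theorem}\label{thm_sphere}
Let $M$ be any closed manifold, let $n\ge1$, and let $\S^{2n}\to E\to M$ be a smooth fiber bundle. Then $E$ carries no Anosov diffeomorphism. The same holds if the fiber is any simply connected closed manifold $F$ with $H^*(F;\Q)\cong\Q[x]/(x^{r+1})$, where $r\ge1$ and $x$ has positive even degree.
\end{theorem}

By \cite[Theorem 1.7]{GRH}, a product of spheres in which some odd dimension occurs exactly once carries no Anosov diffeomorphism. Combining the two statements gives the following.

\begin{cor}\label{cor_products}
For every closed manifold $M$ and every $n\ge1$, the product $M\times\S^{2n}$ carries no Anosov diffeomorphism. If a product of spheres carries an Anosov diffeomorphism, then all its factors are odd-dimensional and each dimension occurs at least twice.
\end{cor}

The same method removes transitivity from Theorems 1.5 and 1.9 of~\cite{GRH}, and it weakens the hypothesis of their Corollary 1.4 for odd spheres.

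\begin{theorem}\label{thm_other}
None of the following manifolds carries an Anosov diffeomorphism:
\begin{enumerate}
\item the total space of a smooth bundle $M\to E\to\S^m$ with $m>\dim M+1$;
\item a product $M\times\S^m$, where $m\ge3$ is odd and the Hurewicz map $\pi_m(M')\to H_m(M';\Q)$ vanishes for every finite cover $M'$ of $M$ (for example, $M$ is aspherical or $\dim M<m$);
\item a simply connected manifold with non-zero Euler characteristic and all Betti numbers at most two.
\end{enumerate}
\end{theorem}

In dimension four we obtain a classification.

\begin{theorem}\label{thm_four}
Every transitive Anosov diffeomorphism of a closed four-manifold is topologically conjugate to a hyperbolic affine automorphism of a flat manifold $\T^4/G$, where $G$ is a finite group acting freely by affine maps.
\end{theorem}

\begin{cor}\label{cor_four}
A closed four-manifold $M$ carries no transitive Anosov diffeomorphism if $\pi_k(M)\ne0$ for some $k\ge2$, or if $\pi_1(M)$ has no finite index subgroup isomorphic to $\Z^4$. This applies to all simply connected four-manifolds, and to all products of two surfaces one of which is hyperbolic.
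\end{cor}

Transitivity enters the proof only through the existence of two closed forms.

\begin{add}\label{add_taut}
Let $f$ be an Anosov diffeomorphism of a closed four-manifold with $\dim E^u=\dim E^s=2$. Suppose that some finite cover has a closed $2$-form that vanishes nowhere on the lift of $E^u$, and a closed $2$-form that vanishes nowhere on the lift of $E^s$. Then $f$ is transitive and the conclusion of Theorem~\ref{thm_four} holds.
\end{add}

Our results fall short of the full statements in two places, and we do not settle either of them. The first was posed in~\cite{GRH}.

\begin{problem}
\textup{(a)} Exclude Anosov diffeomorphisms on the remaining products of spheres other than tori, beginning with $\S^3\times\S^3$. \textup{(b)} Remove transitivity from Theorem~\ref{thm_four}.
\end{problem}

\begin{exk}
Some K3 surfaces have automorphisms of positive entropy, so the $\S^2\times\S^2$ argument of~\cite{GRH} cannot apply to them. Suppose that a K3 surface carried a transitive Anosov diffeomorphism. We show in Section~\ref{sec_sympl} that it would then have, for {\it each} orientation, a symplectic form $\omega$ with $c_1(\omega)\cdot[\omega]=0$. A theorem of Taubes gives $c_1(\omega)=0$. But for the non-complex orientation $c_1(\omega)^2=2\chi+3\sigma=96$, a contradiction. For a general four-manifold the same forms bound the Betti numbers of all finite covers, and these bounds lead to the conjugacy.
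\end{exk}

The following earlier results are closest to ours.
\begin{enumerate}
\item Besides the theorems quoted above, \cite{GRH} excludes Anosov diffeomorphisms on simply connected four-manifolds with $b_2\le4$.
\item Neofytidis~\cite{N1} excluded transitive Anosov diffeomorphisms on the product of a negatively curved manifold and a sphere.
\item Neofytidis~\cite{N2} excluded them on four-manifolds with a Thurston geometry that are not finitely covered by a product of aspherical surfaces. The case of such products was raised by Gogolev and Lafont~\cite[Section 7.2]{GL} and partly treated by Zhang~\cite{Z}. Corollary~\ref{cor_four} answers their question for transitive diffeomorphisms.
\item Ghys~\cite{Gh} classified holomorphic Anosov diffeomorphisms of complex surfaces. In our proof the theorems of Taubes~\cite{T}, Bauer~\cite{Ba} and Li~\cite{Li} take the place of the classification of surfaces.
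\end{enumerate}

Several ideas are borrowed. Passing from foliation cycles to closed forms is due to Sullivan~\cite{Su}. Symplectic forms were built from three-dimensional Anosov flows by Mitsumatsu~\cite{Mi}. Derivations of cohomology rings are a standard tool for fibrations, see Meier~\cite{Me}. Counting periodic points in abelian covers goes back to Hirsch~\cite{H}, and the end of the proof of Theorem~\ref{thm_four} follows the scheme of Franks~\cite{Fr} and Manning~\cite{Ma}.

\section{Periodic points and growth in cohomology}

We use the spectral decomposition and the shadowing lemma freely; see~\cite{Bo,KH}. Write $u=\dim E^u$, $s=\dim E^s$, and let $h>0$ be the topological entropy of $f$. We choose the metric so that $E^u\perp E^s$. Cohomology has real coefficients unless stated otherwise.

Call $f$ {\it oriented} if $E^u$ and $E^s$ are oriented and $df$ preserves both orientations. In this case we orient $M$ by $E^u\oplus E^s$.

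\begin{lemma}\label{lemma_cover}
Let $f\colon M\to M$ be Anosov and let $M_1\to M$ be a finite cover. There is a finite normal cover $M'\to M$, factoring through $M_1$, to which $f$ lifts as a map $f'$ with $(f')^2$ oriented. If $f$ is transitive, then so are all positive powers of $f'$.
\end{lemma}
\begin{proof}
Intersect all subgroups of $\pi_1(M)$ whose index is at most two or at most the degree of $M_1$. The result is a characteristic subgroup of finite index, and $E^u$ and $E^s$ are orientable on the corresponding cover. For Anosov diffeomorphisms, transitivity is equivalent to density of periodic points, and density passes to finite covers and to powers.
\end{proof}

If $f$ is oriented, every fixed point of $f^l$ has index $(-1)^u$. Hence
\begin{equation}\label{eq_lef}
|\Fix(f^l)|=(-1)^u\sum_k(-1)^k\Tr\big((f^*)^l|_{H^k(M)}\big).
\end{equation}
After $f$ is replaced by a power, all basic sets are mixing, and then
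\begin{equation}\label{eq_growth}
|\Fix(f^l)|=(q+o(1))e^{lh}
\end{equation}
for an integer $q\ge1$.

The next proposition replaces transitivity in our cohomological arguments. It is in essence contained in the work of Shub and Williams~\cite{SW} and of Ruelle and Sullivan~\cite{RS}. We include a short proof.

\begin{prop}\label{prop_gap}
Let $f$ be an oriented Anosov diffeomorphism, and let $\rho_k$ be the spectral radius of $f^*$ on $H^k(M)$. Then $\rho_u=e^h>1$, and $\rho_k<\rho_u$ for $k\neq u$.
\end{prop}
\begin{proof}
Let $J^u_l(x)$ be the Jacobian of $df^l$ on $E^u(x)$. Of the singular values of $df^l$, exactly $u$ are at least $\theta^{-l}$, and their product is $J_l^u$. The others are at most $\theta^l$. Therefore
\begin{equation}\label{eq_wedge}
\|\Lambda^k df^l_x\|\le\theta^{l|k-u|}J^u_l(x).
\end{equation}
For small $\varepsilon$, the volume lemma~\cite[Lemma 4.7]{Bo} states that the Bowen ball of length $l$ and radius $\varepsilon$ about $x$ has volume at most $C/J^u_l(x)$. By bounded distortion, $J_l^u\le CJ_l^u(x)$ on this ball. Both estimates use only hyperbolicity and hold at every $x\in M$. Since $M$ is covered by at most $e^{lh+o(l)}$ such balls, $\int_MJ_l^u\le e^{lh+o(l)}$.

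For closed forms $\eta$ and $\zeta$ of degrees $k$ and $\dim M-k$ we now get
$$
\Big|\int_M(f^l)^*\eta\wedge\zeta\Big|\le\theta^{l|k-u|}e^{lh+o(l)}.
$$
By Poincar\'e duality, $\rho_k\le\theta^{|k-u|}e^h$. On the other hand, \eqref{eq_lef} and~\eqref{eq_growth} give $\max_k\rho_k\ge e^h$.
\end{proof}

\section{Proofs of Theorems~\ref{thm_sphere} and~\ref{thm_other}}

We will contradict Proposition~\ref{prop_gap} by finding the leading eigenvalue in two different degrees.

\begin{lemma}\label{lemma_free}
Let $f\colon E\to E$ be an oriented Anosov diffeomorphism. Let $\phi$ be an automorphism of a graded real vector space $V$ that has, in each degree, the same characteristic polynomial as $f^*$ on $H^*(E)$. Then no endomorphism $t$ of positive degree commutes with $\phi$ and makes $V$ a free module over $\R[t]/(t^{r+1})$ with $r\ge1$.
\end{lemma}
\begin{proof}
Suppose that $t$ exists. Let $W\subset V\otimes\C$ be the generalized eigenspace of an eigenvalue of maximal modulus. It is a non-zero direct summand of a free module over the local ring $\C[t]/(t^{r+1})$. So $W$ is free and $0\neq tW\subset W$. This is impossible, because $t$ raises degrees and $W$ lies in degree $u$ by Proposition~\ref{prop_gap}.
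\end{proof}

A diffeomorphism of a bundle need not preserve the cohomology of the base. The next lemma shows that some power preserves the ideal generated by the base classes of positive degree.

\begin{lemma}\label{lemma_ideal}
Let $\mathcal A$ be a finite-dimensional graded-commutative real algebra with $\mathcal A^0=\R$. Let $\mathcal B$ be a graded subalgebra, and suppose that $\mathcal A$ is a free $\mathcal B$-module with a basis $a_0,\dots,a_r$ of homogeneous elements of even degree. Let $\mathcal B^+$ be the part of $\mathcal B$ of positive degree and put $I=\mathcal B^+\mathcal A$. Then every graded automorphism of $\mathcal A$ has a positive power that preserves $I$.
\end{lemma}
\begin{proof}
The graded automorphisms form a real algebraic group, which has finitely many components. Its Lie algebra consists of the derivations of degree zero. So it suffices to show that $\delta(\mathcal B^+)\subset I$ for each such derivation $\delta$.

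Let $b\in\mathcal B^+$ be homogeneous and write $\delta b=\sum c_ia_i$ with homogeneous $c_i\in\mathcal B$. Suppose that some $c_j$ is a non-zero scalar. Then $\deg b=\deg a_j$ is even, so $b$ is central. Let $m$ be the least integer with $b^m=0$. Then
$$
0=\delta(b^m)=\sum_i mb^{m-1}c_i\,a_i .
$$
The coefficient of $a_j$ is $mc_jb^{m-1}\ne0$, a contradiction. Hence all $c_i$ lie in $\mathcal B^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_sphere}]
Let $p\colon E\to M$ have fiber $F$, let $d=\deg x$, and suppose that $f\colon E\to E$ is Anosov. Since $F$ is simply connected, every finite cover of $E$ is an $F$-bundle over a finite cover of $M$. The monodromy acts on $x$ by $\pm1$. By Lemma~\ref{lemma_cover} we may therefore assume that $f$ is oriented and that the monodromy acts trivially on $H^*(F;\Q)$.

In the rational Serre spectral sequence, the only differential that can be non-zero on $x$ is the transgression $d_{d+1}x=e\in H^{d+1}(M;\Q)$, and all earlier differentials vanish. From $0=d_{d+1}(x^{r+1})=(r+1)e\,x^r$ we get $e=0$. Thus $x$ extends to a class $\tilde x\in H^d(E;\Q)$. By the Leray--Hirsch theorem, $\mathcal A=H^*(E)$ is free over $\mathcal B=p^*H^*(M)$ with basis $1,\tilde x,\dots,\tilde x^r$. The ideal $I=\mathcal B^+\mathcal A$ is the kernel of the restriction to $F$.

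By Lemma~\ref{lemma_ideal} we may assume that $f^*I=I$. Then $f^*\tilde x\equiv c\tilde x \pmod I$ with $c\in\Q$. The number $c$ is an eigenvalue of an invertible integer matrix, so $c=\pm1$. Passing to $f^2$, we may assume that $c=1$.

Let $V=\bigoplus_{j\ge0}I^j/I^{j+1}$, graded by cohomological degree. Let $\phi$ be induced by $f^*$ and let $t$ be multiplication by $\tilde x$. These maps commute, because $f^*\tilde x-\tilde x\in I$. We have
$$
I^j/I^{j+1}=\bigoplus_{i=0}^r\big((\mathcal B^+)^j/(\mathcal B^+)^{j+1}\big)\tilde x^i
$$
and $\tilde x^{r+1}\in I$. So $V$ is free over $\R[t]/(t^{r+1})$, contrary to Lemma~\ref{lemma_free}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_other}]
Each of the three classes is closed under finite covers. So it suffices to exclude an oriented Anosov diffeomorphism $f$.

(1) The Serre spectral sequence degenerates for dimensional reasons. Hence $H^*(E)$ is free over $\R[y]/(y^2)$, where $y$ is pulled back from the generator of $H^m(\S^m)$. Moreover $y$ spans $H^m(E)$, so we may assume that $f^*y=y$. Lemma~\ref{lemma_free}, with $t$ the multiplication by $y$, gives a contradiction.

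(2) The class $S=[\mathrm{pt}\times\S^m]$ spans the Hurewicz image in $H_m(M\times\S^m;\Q)$, so we may assume that $f_*S=S$. The semisimple part $\phi$ of $f^*$ is again a graded algebra automorphism, and it preserves evaluation on $S$. Hence there is a $\phi$-invariant class $y$ of degree $m$ with $\langle y,S\rangle=1$. We have $y^2=0$, and $1,y$ is a basis of $H^*(M\times\S^m)$ over $H^*(M)$. Lemma~\ref{lemma_free} applies again.

(3) We argue as in~\cite{GRH}, with Proposition~\ref{prop_gap} in place of the Ruelle--Sullivan class. Since $e(E^u)\smallsmile e(E^s)=e(TM)\ne0$, the Euler class $e(E^u)$ is a non-zero invariant vector in $H^u(M)$. On this space $f^*$ also has an eigenvalue of modulus greater than one, and it has determinant $\pm1$. Hence $b_u(M)\ge3$.
\end{proof}

\section{Ruelle--Sullivan currents and symplectic forms}\label{sec_sympl}

Let $f$ be oriented. Denote by $\xi^s$ the positive unit $s$-vector field of $E^s$. Denote by $\zeta^s$ the continuous $s$-form with kernel $E^u$ and $\zeta^s(\xi^s)=1$. Define $\xi^u$ and $\zeta^u$ in the same way, and put $\vol=\zeta^u\wedge\zeta^s$.

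We call $f$ {\it taut} if there are smooth closed forms $\eta^u$ and $\eta^s$, of degrees $u$ and $s$, such that $\eta^u(\xi^u)>0$ and $\eta^s(\xi^s)>0$ everywhere. Tautness passes to powers and to oriented lifts.

\begin{prop}\label{prop_taut}
A transitive oriented Anosov diffeomorphism is taut.
\end{prop}
\begin{proof}
Ruelle and Sullivan~\cite{RS} showed that integration over stable plaques against the Margulis transverse measure defines a closed $s$-dimensional current $T$. This measure is positive on open subsets of transversals. So
$$
T(\zeta)=\int_M\zeta(\xi^s)\,d\nu
$$
for a finite measure $\nu$ of full support. The formula makes sense for all continuous $s$-forms $\zeta$.

We smooth $T$. Choose smooth vector fields $X_1,\dots,X_N$ that span every tangent space, and let $\varphi_t$ be the time-one map of $\sum t_iX_i$. There is a ball $U\subset\R^N$ about $0$ such that the map $(t,x)\mapsto(x,\varphi_t(x))$ is a submersion $U\times M\to M\times M$, and $(\varphi_t^*\zeta^s)(\xi^s)\ge1/2$ for all $t\in U$. Let $\rho\ge0$ be a smooth function with compact support in $U$ and $\rho(0)>0$. By the submersion property, the operator $\zeta\mapsto\int\rho(t)\varphi_t^*\zeta\,dt$ has a smooth kernel. It also commutes with $d$. Hence there is a smooth closed $u$-form $\eta^u$ with
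$$
\int_M\eta^u\wedge\zeta=\int\rho(t)\,T(\varphi_t^*\zeta)\,dt
$$
for all continuous $\zeta$.

On functions the same operator has a continuous kernel $k(x,y)\ge0$ with respect to $\vol$, and $k(y,y)>0$. For continuous $g\ge0$, taking $\zeta=g\zeta^s$ gives
$$
\int_M g\,\eta^u(\xi^u)\vol\ \ge\ \frac12\int_M g(y)\Big(\int_M k(x,y)\,d\nu(x)\Big)\vol(y).
$$
Therefore $\eta^u(\xi^u)(y)\ge\frac12\int k(x,y)\,d\nu(x)$ for every $y$. The right-hand side is positive because $\nu$ has full support. The same argument for $f^{-1}$ gives $\eta^s$.
\end{proof}

For the rest of this section, $f\colon M\to M$ is an oriented taut Anosov diffeomorphism with $u=s=2$.

\begin{prop}\label{prop_sympl}
For each of its two orientations, $M$ has a symplectic form $\omega$ that induces this orientation and satisfies $c_1(\omega)\cdot[\omega]=0$.
\end{prop}
\begin{proof}
Reversing the orientation of $E^s$ and the sign of $\eta^s$ reverses the orientation of $M$. So it suffices to treat the orientation of $E^u\oplus E^s$.

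For large $k$, the form $(f^k)^*\eta^u-\eta^u$ is positive on $E^u$ and the form $(f^{-k})^*\eta^s-\eta^s$ is positive on $E^s$. Replace $\eta^u$ and $\eta^s$ by these forms. Since $f^*$ preserves the intersection form, we now have
\begin{equation}\label{eq_orth}
c\cdot(f^j)^*[\eta^u]=c\cdot(f^j)^*[\eta^s]=0
\end{equation}
for all $j\in\Z$ and all $f^*$-invariant classes $c\in H^2(M)$.

Put
$$
\alpha=(f^l)^*\eta^u,\qquad\beta=(f^{-l})^*\eta^s,\qquad\omega=\alpha+\beta .
$$
These forms are smooth and closed. Let $J^u_l$ be the Jacobian of $df^l$ on $E^u$, and let $J^s_l$ be the Jacobian of $df^{-l}$ on $E^s$. Both are at least $\theta^{-2l}$. Below, $C$ denotes constants that do not depend on $l$.

In the invariant splitting $\Lambda^2TM=\Lambda^2E^u\oplus(E^u\otimes E^s)\oplus\Lambda^2E^s$, the map $\Lambda^2df^l$ has norm $J^u_l$ on the first summand and norm at most $\theta^{2l}J_l^u$ on the other two. A symmetric statement holds for $f^{-l}$. Hence
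$$
\alpha=J^u_l\big(a_l\zeta^u+O(\theta^{2l})\big),\qquad
\beta=J^s_l\big(b_l\zeta^s+O(\theta^{2l})\big),
$$
where the functions $a_l=\eta^u(\xi^u)\circ f^l$ and $b_l=\eta^s(\xi^s)\circ f^{-l}$ take values in $[C^{-1},C]$. For large $l$ it follows that
$$
\alpha\wedge\beta\ge C^{-1}J^u_lJ^s_l\vol .
$$
The form $\alpha\wedge\alpha$ is the pullback of the fixed $4$-form $\eta^u\wedge\eta^u$ by $f^l$, and the full Jacobian of $f^l$ is at most $J_l^u$. So $|\alpha\wedge\alpha|\le CJ_l^u$, and likewise $|\beta\wedge\beta|\le CJ_l^s$. Both Jacobians tend to infinity uniformly, so $\omega\wedge\omega>0$ for large $l$. Thus $\omega$ is symplectic.

We have $\alpha(\xi^u)\ge C^{-1}J^u_l$ and $|\beta(\xi^u)|\le C$, so $\omega$ is positive on $E^u$ for large $l$. The $\omega$-orthogonal complement of $E^u$ is then a symplectic plane bundle. Projection along $E^u$ identifies it with $E^s$, and the orientations agree because $\omega\wedge\omega>0$. Hence
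$$
c_1(\omega)=e(E^u)+e(E^s).
$$
This class is $f^*$-invariant, so~\eqref{eq_orth} gives $c_1(\omega)\cdot[\omega]=0$.
\end{proof}

We need two results from Seiberg--Witten theory. As usual, $b^+$ and $b^-$ are the positive and negative indices of the intersection form.

\begin{theorem}\label{thm_sw}
Let $(X,\omega)$ be a closed symplectic four-manifold.
\begin{enumerate}
\item \textup{(Taubes~\cite[Theorem 0.2]{T})} If $b^+(X)\ge2$, then $-c_1(\omega)$ is Poincar\'e dual to a possibly empty embedded symplectic surface. In particular, $c_1(\omega)\cdot[\omega]=0$ implies $c_1(\omega)=0$.
\item \textup{(Bauer~\cite[Corollary 1.2]{Ba}, Li~\cite{Li})} If $c_1(\omega)$ is a torsion class, then $b^+(X)\le3$.
\end{enumerate}
\end{theorem}

\begin{prop}\label{prop_betti}
We have $\chi(M)=0$ and $b_1(M)\in\{3,4\}$.
\end{prop}
\begin{proof}
Proposition~\ref{prop_sympl} gives $b^+\ge1$ and $b^-\ge1$. Suppose that $b^+=b^-=1$. We use the argument of~\cite{GRH} for $\S^2\times\S^2$. The intersection form has rank two and determinant $-1$, so its two isotropic lines are rational. The map $(f^*)^2$ preserves each of them and so acts on each by $\pm1$. This contradicts Proposition~\ref{prop_gap}.

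We can therefore choose the orientation so that $b^+\ge2$. Proposition~\ref{prop_sympl} and Theorem~\ref{thm_sw} give $b^+\in\{2,3\}$ and
$$
0=c_1(\omega)^2=2\chi+3\sigma=4-4b_1+5b^+-b^- .
$$
Thus $b^-\equiv b^+\pmod4$, and in particular $b^-\ge2$. The same two results, applied to the opposite orientation, give $b^-\in\{2,3\}$. Hence $b^-=b^+$. It follows that $b_1=b^++1$ and $\chi=0$.
\end{proof}

\section{Proofs of Theorem~\ref{thm_four} and Addendum~\ref{add_taut}}

Let $f_0\colon M_0\to M_0$ be the given diffeomorphism. By the Franks--Newhouse theorem we may assume that $u=s=2$. If $f_0$ is transitive, it satisfies the hypothesis of Addendum~\ref{add_taut} by Lemma~\ref{lemma_cover} and Proposition~\ref{prop_taut}. So it suffices to prove the addendum.

By Lemma~\ref{lemma_cover}, every finite cover of $M_0$ is finitely covered by a manifold with an oriented taut Anosov diffeomorphism. Betti numbers do not decrease in finite covers, so Proposition~\ref{prop_betti} gives $b_1\le4$ for all finite covers of $M_0$. Let $b$ be the largest value attained.

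Using Lemma~\ref{lemma_cover} again, choose a finite normal cover $M\to M_0$ with $b_1(M)=b$, a lift $f_1$ of $f_0$ to $M$, and a power $f$ of $f_1$ that is oriented, is taut and satisfies~\eqref{eq_growth}. Then $b\in\{3,4\}$. Every finite cover $M'$ of $M$ has $b_1=b_3=b$ and $\chi=0$, hence $b_2=2b-2$. Pullback in rational cohomology is injective, so
\begin{equation}\label{eq_same}
H^*(M;\Q)\to H^*(M';\Q)\ \text{ is an isomorphism for every finite cover } M'.
\end{equation}

Let $H=H_1(M;\Z)/\text{torsion}\cong\Z^b$, and let $A$ be the automorphism of $H$ induced by $f$. Let $\hat M\to M$ be the cover with deck group $H$, and let $\pi\colon M\to\T^b=(H\otimes\R)/H$ be a map that classifies it. Fix a lift $\hat f$ of $f$ to $\hat M$, so that $\hat f\circ\gamma=A(\gamma)\circ\hat f$ for $\gamma\in H$.

If $x\in\Fix(f^l)$ and $\hat x$ is a lift of $x$, then $\hat f^l(\hat x)=\gamma\hat x$ for some $\gamma\in H$. The image $\kappa_l(x)$ of $\gamma$ in $H/(A^l-1)H$ does not depend on the choice of $\hat x$.

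\begin{lemma}\label{lemma_equi}
No eigenvalue of $A$ is a root of unity. For every $l\ge1$, all fibers of the map $\kappa_l\colon\Fix(f^l)\to H/(A^l-1)H$ have the same cardinality.
\end{lemma}
\begin{proof}
Let $H'\subset H$ be a subgroup of finite index that contains $(A^l-1)H$, and put $\Gamma=H/H'$. The map $\hat f^l$ descends to a diffeomorphism $g$ of $M'=\hat M/H'$ that commutes with $\Gamma$. For $\gamma\in\Gamma$, the map $\gamma^{-1}g$ is an oriented Anosov diffeomorphism covering $f^l$. By~\eqref{eq_same} it has the same Lefschetz number as $f^l$, so by~\eqref{eq_lef} it has the same number of fixed points. These fixed points are exactly the lifts of the points $x\in\Fix(f^l)$ for which $\kappa_l(x)$ maps to $\gamma$. The number of such $x$ is therefore $|\Fix(f^l)|/|\Gamma|$.

Suppose that $A$ has a root of unity as an eigenvalue. Choose $l$ so that $A^l-1$ is singular and $\Fix(f^l)\ne\varnothing$. Then $|\Gamma|$ can be made arbitrarily large, although it divides $|\Fix(f^l)|$. This contradiction proves the first claim. For the second, take $H'=(A^l-1)H$.
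\end{proof}

Next we compute the homology of $\hat M$. We use Laurent's theorem~\cite{La}: {\it the Zariski closure of any subset of a finitely generated subgroup of $(\C^*)^b$ is a finite union of cosets of algebraic subtori.}

\begin{lemma}\label{lemma_hat}
We have $H_j(\hat M;\C)=0$ for $j>4-b$, and $H_{4-b}(\hat M;\C)\cong\C$.
\end{lemma}
\begin{proof}
Let $R=\C[H]$. The cellular chain complex $C_*$ of $\hat M$ with complex coefficients is a finite complex of finitely generated free $R$-modules. The maximal ideals of $R$ correspond to the points of the algebraic torus $\mathcal T=\Hom(H,\C^*)$. Let $\Sigma$ be the set of $\psi\in\mathcal T$ for which the twisted homology $H_*(M;\C_\psi)=H_*(C_*\otimes_R\C_\psi)$ is non-zero. This set is defined by rank conditions, so it is Zariski closed. It is invariant under $\psi\mapsto\psi\circ A$, because $f$ is a homeomorphism.

If $H'\subset H$ has finite index, then $H_*(\hat M/H';\C)$ is the direct sum of the spaces $H_*(M;\C_\psi)$ over the characters $\psi$ that are trivial on $H'$. So by~\eqref{eq_same} the only point of finite order in $\Sigma$ is $1$.

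We claim that $\Sigma=\{1\}$. Let $\psi\in\Sigma$. Its $A$-orbit lies in the finitely generated group $\Hom(H,\psi(H))$. By Laurent's theorem, each irreducible component of the Zariski closure of this orbit is a coset $\psi'S\subset\Sigma$ of a subtorus $S$. Some power $A^k$ preserves this component. Then $A^k$ preserves $S$ and fixes the image of $\psi'$ in $\mathcal T/S$. By Lemma~\ref{lemma_equi}, $A^k$ has only finitely many fixed points in $\mathcal T/S$, and they form a group. Thus $\psi'$ has finite order modulo $S$. Since $S$ is divisible, $\psi'S$ contains a point of finite order, and such points are then Zariski dense in $\psi'S$. This forces $\psi'S=\{1\}$. As this holds for every component, $\psi=1$.

A finite free complex over a local ring is acyclic if it is acyclic modulo the maximal ideal. Hence the finitely generated $R$-modules $H_j(\hat M;\C)$ are supported at the augmentation ideal. They therefore have finite length, and all their composition factors are the trivial module $\C$. The Koszul resolution shows that $\Ext^p_R(\C,R)$ is $\C$ for $p=b$ and is zero otherwise. So the universal coefficient spectral sequence
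$$
\Ext^p_R\big(H_j(\hat M;\C),R\big)\Longrightarrow H^{p+j}\big(\Hom_R(C_*,R)\big)=H_c^{p+j}(\hat M;\C)
$$
is concentrated in the column $p=b$. Thus $H^i_c(\hat M;\C)=0$ for $i<b$, and $H_c^b(\hat M;\C)\cong\C$. Poincar\'e duality on $\hat M$ completes the proof.
\end{proof}

\begin{lemma}\label{lemma_bij}
We have $b=4$, the automorphism $A$ is hyperbolic, and $\kappa_l$ is a bijection for every $l\ge1$.
\end{lemma}
\begin{proof}
Suppose that $b=3$, so that $b_2(M)=4$. The spectral sequence of the cover $\hat M\to M$ gives an exact sequence
$$
H_2(M;\Q)\xrightarrow{\ \pi_*\ }H_2(\T^3;\Q)\longrightarrow H_0\big(H;H_1(\hat M;\Q)\big).
$$
By Lemma~\ref{lemma_hat} the last term has dimension at most one, so $\pi_*\ne0$.

The characteristic polynomial of $A$ is an integer cubic with constant term $\pm1$, and neither $1$ nor $-1$ is a root. So it is irreducible over $\Q$. The characteristic polynomial $P$ of $\Lambda^2A$, which is conjugate to $\pm(A^T)^{-1}$, is then irreducible too. The image of $\pi_*$ is $\Lambda^2A$-invariant, so $\pi_*$ is onto. Thus the eigenvalues of $f_*$ on $H_2(M;\Q)$ are the three roots of $P$ and one of $\pm1$. This set is closed under inversion, because $f_*$ preserves the intersection form. Inversion then acts on the three roots of $P$ as an involution without fixed points, which is impossible.

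Hence $b=4$. By Lemma~\ref{lemma_hat}, $\hat M$ has the rational homology of a point, so $\pi\colon M\to\T^4$ is an isomorphism on rational homology. Now~\eqref{eq_lef} gives
$$
|\Fix(f^l)|=|\det(1-A^l)|=|H/(A^l-1)H|,
$$
and Lemma~\ref{lemma_equi} shows that $\kappa_l$ is a bijection.

Let $\mu$ run over the eigenvalues of $A$, with multiplicity. Put $\lambda=\prod_{|\mu|>1}|\mu|$ and $p_l=\prod_{|\mu|=1}|1-\mu^l|$. Then $p_l>0$ and $|\Fix(f^l)|=\lambda^lp_l(1+o(1))$. By~\eqref{eq_growth} the ratios $p_{l+1}/p_l$ are bounded. If some eigenvalues had modulus one, we could let $l\to\infty$ along a sequence on which $\mu^l\to1$ for all of them. Then $p_l\to0$ and $p_{l+1}\to p_1>0$, a contradiction.
\end{proof}

We now recall the construction of Franks' semiconjugacy~\cite{Fr}. Since $A$ is hyperbolic, the operator $v\mapsto Av-v\circ f$ is invertible on the space of continuous maps $M\to H\otimes\R$. Let $\hat\pi\colon\hat M\to H\otimes\R$ be an equivariant lift of $\pi$. The map $\hat\pi\circ\hat f-A\hat\pi$ descends to $M$, so it equals $Av-v\circ f$ for some $v$. Then $\hat\Phi=\hat\pi+v$ is equivariant and satisfies $\hat\Phi\circ\hat f=A\hat\Phi$. It descends to a map $\Phi\colon M\to\T^4$ with $\Phi\circ f=A\circ\Phi$.

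\begin{lemma}\label{lemma_conj}
The diffeomorphism $f$ is transitive and $\Phi$ is a homeomorphism.
\end{lemma}
\begin{proof}
If $\hat f^l(\hat x)=\gamma\hat x$, then $\hat\Phi(\hat x)=(A^l-1)^{-1}\gamma$. The map $(A^l-1)^{-1}$ identifies $H/(A^l-1)H$ with $\Fix(A^l)\subset\T^4$. So by Lemma~\ref{lemma_bij}, $\Phi$ maps $\Fix(f^l)$ bijectively onto $\Fix(A^l)$ for every $l$. Hence $\Phi$ is a bijection between the periodic points of $f$ and those of $A$.

The periodic points of $A$ are dense, so the images of the finitely many basic sets of $f$ cover $\T^4$. These images are closed and invariant, and $A$ has a dense orbit. So some basic set $\Omega_0$ maps onto $\T^4$.

Let $O$ be a periodic orbit of $A$. The set $\Omega_0\cap\Phi^{-1}(O)$ is non-empty, compact and invariant, so it contains arbitrarily fine periodic pseudo-orbits. Shadowing gives a periodic orbit in $\Omega_0$ whose image stays close to $O$. This image equals $O$, because $A$ is expansive. By injectivity on periodic points, every periodic point of $f$ lies in $\Omega_0$. So $\Omega_0$ is the only basic set. Every orbit tends to it in both time directions and is therefore chain recurrent. By shadowing, periodic points are dense, and $f$ is transitive.

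The map $\Phi$ is onto, and it remains to prove that it is injective. The set
$$
K=\{(x,y)\in M\times M:\Phi(x)=\Phi(y)\}
$$
is compact and invariant under the Anosov diffeomorphism $f\times f$. It contains the diagonal $\Delta$, and all its periodic points lie in $\Delta$. Since $A$ is expansive, an orbit that stays close enough to $K$ lies in $K$. So every sufficiently fine periodic pseudo-orbit in $K$ is shadowed by a periodic orbit in $\Delta$. It follows that every chain recurrent point of $(f\times f)|_K$ lies in $\Delta$.

In particular, the $\alpha$- and $\omega$-limit sets of any $z\in K$ lie in $\Delta$. Since $f$ is transitive, there are arbitrarily fine pseudo-orbits in $\Delta$ from the $\omega$-limit set to the $\alpha$-limit set. Thus $z$ itself is chain recurrent in $K$, and $z\in\Delta$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm_four} and Addendum~\ref{add_taut}]
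Since $f$ is transitive, so is $f_0$. Let $G$ be the deck group of $M\to M_0$. The lift $f_1$ normalizes the finite group $G$, so some power $f^j$ commutes with $G$. It also commutes with $f_1$. Therefore $\Phi$ conjugates $f_1$ and all elements of $G$ to homeomorphisms of $\T^4$ that commute with $A^j$.

Such a homeomorphism is affine, as is well known~\cite{W}. Indeed, write its lift as $z\mapsto Lz+w(z)$ with $L$ linear and $w$ periodic. Then $L$ commutes with $A^j$, and $A^jw-w\circ A^j$ is constant. The operator $w\mapsto A^jw-w\circ A^j$ is injective and maps the constants onto the constants, so $w$ is constant.

Thus $G$ acts freely on $\T^4$ by affine maps. The map $\Phi$ descends to a homeomorphism $M_0\to\T^4/G$, which conjugates $f_0$ to an affine map. The linear part of this map is hyperbolic, because one of its powers is $A$.
\end{proof}

\begin{thebibliography}{GRH}

\bibitem[Ba]{Ba} S. Bauer, {\it Almost complex 4-manifolds with vanishing first Chern class}, J. Differential Geom. 79 (2008), 25--32.

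\bibitem[Bo]{Bo} R. Bowen, {\it Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem[Fr]{Fr} J. Franks, {\it Anosov diffeomorphisms}, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970, 61--93.

\bibitem[Gh]{Gh} \'E. Ghys, {\it Holomorphic Anosov systems}, Invent. Math. 119 (1995), 585--614.

\bibitem[GL]{GL} A. Gogolev and J.-F. Lafont, {\it Aspherical products which do not support Anosov diffeomorphisms}, Ann. Henri Poincar\'e 17 (2016), 3005--3026.

\bibitem[GRH]{GRH} A. Gogolev and F. Rodriguez Hertz, {\it Manifolds with higher homotopy which do not support Anosov diffeomorphisms}, Bull. Lond. Math. Soc. 46 (2014), 349--366. Statement numbers refer to arXiv:1212.4514.

\bibitem[H]{H} M. Hirsch, {\it Anosov maps, polycyclic groups and homology}, Topology 10 (1971), 177--183.

\bibitem[KH]{KH} A. Katok and B. Hasselblatt, {\it Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

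\bibitem[La]{La} M. Laurent, {\it \'Equations diophantiennes exponentielles}, Invent. Math. 78 (1984), 299--327.

\bibitem[Li]{Li} T.-J. Li, {\it Quaternionic bundles and Betti numbers of symplectic 4-manifolds with Kodaira dimension zero}, Int. Math. Res. Not. (2006), Art. ID 37385.

\bibitem[Ma]{Ma} A. Manning, {\it There are no new Anosov diffeomorphisms on tori}, Amer. J. Math. 96 (1974), 422--429.

\bibitem[Me]{Me} W. Meier, {\it Rational universal fibrations and flag manifolds}, Math. Ann. 258 (1982), 329--340.

\bibitem[Mi]{Mi} Y. Mitsumatsu, {\it Anosov flows and non-Stein symplectic manifolds}, Ann. Inst. Fourier 45 (1995), 1407--1421.

\bibitem[N1]{N1} C. Neofytidis, {\it Anosov diffeomorphisms of products I. Negative curvature and rational homology spheres}, arXiv:1709.05511.

\bibitem[N2]{N2} C. Neofytidis, {\it Anosov diffeomorphisms on Thurston geometric 4-manifolds}, arXiv:1912.01583.

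\bibitem[New]{New} S. Newhouse, {\it On codimension one Anosov diffeomorphisms}, Amer. J. Math. 92 (1970), 761--770.

\bibitem[RS]{RS} D. Ruelle and D. Sullivan, {\it Currents, flows and diffeomorphisms}, Topology 14 (1975), 319--327.

\bibitem[SW]{SW} M. Shub and R. Williams, {\it Entropy and stability}, Topology 14 (1975), 329--338.

\bibitem[Sm]{Sm} S. Smale, {\it Differentiable dynamical systems}, Bull. Amer. Math. Soc. 73 (1967), 747--817.

\bibitem[Su]{Su} D. Sullivan, {\it Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976), 225--255.

\bibitem[T]{T} C. H. Taubes, {\it SW$\Rightarrow$Gr: from the Seiberg--Witten equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. 9 (1996), 845--918.

\bibitem[W]{W} P. Walters, {\it Topological conjugacy of affine transformations of tori}, Trans. Amer. Math. Soc. 131 (1968), 40--50.

\bibitem[Z]{Z} D. Zhang, {\it Anosov diffeomorphisms on a product of surfaces}, arXiv:2205.11296.

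\end{thebibliography}
\end{document}
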